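\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{mainthm}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjS}{Conjecture S}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Ind}{\mathrm{Ind}}

\title{On elliptic curves with $p$-isogenies and\\ unexpected ranks of modular abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve without complex multiplication over a number field of degree $d$. Can $E$ have a $p$-isogeny, or a small mod $p$ Galois image, when $p$ is large in terms of $d$? The essential cases have resisted Mazur's method because every relevant root number is $-1$. We prove that any such curve produces an irreducible Artin representation of bounded order that occurs in the Mordell--Weil groups of many modular abelian varieties of level $p$ or $p^2$, although no root number forces it to. As a result, a sparsity conjecture for unexpected ranks implies uniform boundedness of non-CM isogenies and Serre's uniformity conjecture, in every degree. For real quadratic fields in which $p$ splits, quadratic twists are enough.
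\end{abstract}

\section{Introduction}

The prime degrees of isogenies between elliptic curves are completely known over the rationals.

\begin{theorem*}[Mazur, {\cite[Theorem~1]{Mazur}}]
If an elliptic curve over $\Q$ has a rational isogeny of prime degree $p$, then $p\le 19$ or $p\in\{37,43,67,163\}$.
\end{theorem*}

Over a number field $K$ one must exclude complex multiplication (CM), and it is then expected that $p$ is bounded in terms of $d=[K:\Q]$ alone. This is open already for $d=2$. The bounds of Momose \cite{Momose} and of Larson and Vaintrob \cite{LV} depend on $K$, and the uniform bounds of Banwait and Derickx \cite{BD} need a condition on the isogeny signature. Michaud-Jacobs \cite[Theorem~1]{MJ} treats curves semistable at $p$ over real quadratic fields of class group exponent at most $3$. An unramified $p>37$ must then split in $K$ and divide $\mathrm{Norm}_{K/\Q}(\epsilon^{12}-1)$, where $\epsilon$ is a fundamental unit. This leaves a set of primes that varies with $K$.

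The central difficulty is the curve $X_0^+(p)$, whose rational points lift to points of degree at most $2$ on $X_0(p)$. Elkies \cite{Elkies} conjectured that for large $p$ these are all cusps or CM points; see \cite{ADK} for recent work. Every newform attached to $X_0^+(p)$ has root number $-1$, so one expects no quotient of rank zero. The same is true of $X_{\mathrm{ns}}^+(p)$, which by \cite{Serre,Mazur,BPR} is the only remaining case of Serre's uniformity question over $\Q$.

Derickx and Stoll \cite{DS} have studied what follows if central zeros not forced by a root number are sparse. Under such a conjecture they show that, for fixed $d$ and large $p$, every non-cuspidal point of degree $d$ on $X_0(p)$ lies above a point of degree $d/2$ on $X_0^+(p)$. This leaves Elkies' conjecture untouched. We show that the points coming from $X_0^+(p)$ and $X_{\mathrm{ns}}^+(p)$ also produce unexpected rank, unless they have CM. One only has to look in the right Artin twist.

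All newforms in this paper have weight $2$ and trivial character. For a newform $f$ we write $A_f$ for the abelian variety over $\Q$ attached to its Galois orbit. Let $\tau$ be an irreducible Artin representation of $\Gal(\Qbar/\Q)$. Its \emph{order} is the order of its image, and it \emph{occurs in $A_f$} if it is a subrepresentation of $A_f(\Qbar)\otimes\C$. We call $\tau$ \emph{unforced at level $N$} if either $\tau$ is not self-dual, or the root number $w(f\otimes\tau)$ is $+1$ for every newform $f$ of level $N$. Put
\[
u_B(N,\tau)=\#\{\text{newforms } f \text{ of level } N:\ \dim A_f>B \text{ and } \tau \text{ occurs in } A_f\}.
\]
Our main result is unconditional.

\begin{mainthm}\label{Thm1}
Let $d\ge1$ and $B\ge 0$. There are positive constants $n=n(d)$, $c=c(d,B)$ and $p_0=p_0(d,B)$ with the following property. Let $E$ be a non-CM elliptic curve over a number field $K$ of degree at most $d$, and let $p>p_0$ be prime. Suppose that either
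\begin{itemize}
\item $E$ has a $K$-rational $p$-isogeny, and $N=p$; or
\item the mod $p$ Galois image of $E$ lies in a non-split Cartan subgroup, and $N=p^2$.
\end{itemize}
Then there is an irreducible Artin representation $\tau$ of order at most $n$, unforced at level $N$, such that
\[
u_B(N,\tau)\ge c\sqrt{N/\log N}.
\]
\end{mainthm}

We expect that this conclusion cannot hold for large $p$.

\begin{conjS}
For every $n$ there is a $B$ such that
\[
u_B(N,\tau)=o\big(\sqrt{N/\log N}\big),
\]
uniformly over the irreducible $\tau$ of order at most $n$ that are unforced at level $N$, as $N$ tends to infinity through \textup{(i)} the primes, or \textup{(ii)} the squares of primes.
\end{conjS}

This is an analogue for Artin twists of the sparsity conjectures in \cite{DS}. The uniformity in $\tau$ is essential, and our reason for believing it is only heuristic. The Birch and Swinnerton-Dyer conjecture predicts that if $\tau$ occurs in $A_f$, then at least $\dim A_f$ conjugate central values vanish together. The model of \cite{DFK} suggests that each does so with probability a negative power of the conductor. The number of $\tau$ of bounded order grows only polynomially with the conductor, so unforced vanishing should die out once $\dim A_f$ is large. The CM newforms of level $p^2$ need not follow this model, but there are only $O(\sqrt p\log p)$ of them.

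\begin{mainthm}\label{Thm2}
Let $E$ run over the non-CM elliptic curves over all number fields $K$ of degree at most $d$.
\begin{enumerate}[\upshape(i)]
\item Assume Conjecture \textup{S(i)}. Then the degrees of the $K$-rational cyclic isogenies of $E$ are bounded in terms of $d$. In particular, for all large $M$ the rational points of $X_0^+(M)$ are cusps or CM points.
\item Assume Conjecture \textup{S(i)} and \textup{S(ii)}. Then the mod $p$ Galois image of $E$ contains $\SL_2(\F_p)$ for all $p$ large in terms of $d$. In particular, Serre's uniformity question has a positive answer.
\end{enumerate}
\end{mainthm}

We do not prove Conjecture S, so the uniformity conjectures themselves remain open. A different conditional approach, through the Bombieri--Lang conjecture, is given in \cite{BL}.

The constant $p_0$ in Theorem \ref{Thm1} is ineffective. For the split primes left over in \cite{MJ}, we have an explicit result that involves only classical $L$-functions.

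\begin{mainthm}\label{Thm3}
Let $K$ be a real quadratic field with character $\chi_K$, and let $p\ge5$ be a prime that splits in $K$. Suppose that some non-CM elliptic curve over $K$ has a $K$-rational $p$-isogeny. Then there are at least
\[
\sqrt{\frac{p}{1680\log_2p}}-1
\]
newforms $f$ of level $p$ with $w(f)=w(f\otimes\chi_K)=+1$ and
\[
L(f,1)\,L(f\otimes\chi_K,1)=0.
\]
\end{mainthm}

Several of our tools have earlier sources. Playing Hecke relations against gonality is the method of \cite{DS}, and the gonality bound is Ogg's \cite{Ogg}. Our use of the $2$-adic logarithm is in the spirit of Coleman \cite{Coleman}. Twisting by $\chi_K$ goes back to Ellenberg \cite{Ellenberg}. Points isogenous to a fixed non-CM point were used to produce rank growth by Harris \cite{Harris} and Wuthrich \cite{Wuthrich}, and root numbers in division towers were studied by Rohrlich \cite{Roh08}. The main new step is Proposition \ref{key}. It extracts from any non-CM isogeny class, with finitely many exceptions in each degree, a four-point divisor all of whose Galois constituents are unforced.

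In Section 2 we show that a short divisor on a modular curve has non-zero image in many factors of the Jacobian. In Section 3 we apply this to quadratic fields and prove Theorem \ref{Thm3}. In Section 4 we construct the four-point divisor and compute its root numbers. In Section 5 we prove Theorems \ref{Thm1} and \ref{Thm2}.

\section{Hecke translates of divisors}

\subsection{Divisors that reduce to zero}

We begin with a lemma on arbitrary curves. Its point is that the multiplicities of the divisor play no role.

\begin{lemma}\label{log}
Let $F/\Q_2$ be a finite extension with ramification index $e$, ring of integers $\mathcal O$ and residue field $k$. Let $\mathcal X/\mathcal O$ be a smooth proper curve with geometrically connected fibres, and let $\gamma$ be the least degree of a non-constant function on $\mathcal X_k$. Let $Z\neq0$ be a divisor on $\mathcal X_F$ whose reduction is the zero divisor, and whose support has $s$ geometric points. If the class of $Z$ is torsion, then
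\[
s\ge\frac{\gamma}{e\log_2(2\gamma)}.
\]
\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformiser, and normalise the valuation by $v(\varpi)=1$. Replacing $Z$ by a multiple, write $Z=\operatorname{div}\varphi$, with $\varphi$ scaled to have no zero or pole along $\mathcal X_k$. The reduction of $\varphi$ has trivial divisor, so we may assume that it equals $1$.

Let $A$ be the coordinate ring of the affine scheme obtained by removing from $\mathcal X$ the closure of the support of $Z$. Let $\hat A$ be its $\varpi$-adic completion. Then $\varphi\in1+\varpi A$, so $\log\varphi$ converges in $\hat A[1/\varpi]$.

Let $y$ be one of the closed points removed from $\mathcal X_k$. The completed local ring of $\mathcal X$ at $y$ is $\mathcal O_y[[t]]$, with $\mathcal O_y/\mathcal O$ unramified. By Weierstrass preparation,
\[
\varphi=u(t)\prod_{i=1}^{s_y}(t-t_i)^{n_i},
\]
where $u$ is a unit, the $n_i$ are non-zero, and the $t_i$ are distinct with $v(t_i)>0$. We have $\sum_y s_y\deg y=s$. Put $\pi_j=\sum_in_it_i^j$. Since $Z$ reduces to zero, $\pi_0=0$, and so $\varphi=u\prod(1-t_i/t)^{n_i}$. The ring $\hat A$ maps to the $\varpi$-adic completion of $\mathcal O_y((t))$, and modulo $\varpi$ this map is Laurent expansion at $y$. In that completion $u\equiv1\pmod\varpi$, and
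\begin{equation}\label{expansion}
\log\varphi=\log u(t)-\sum_{j\ge1}\frac{\pi_j}{j}\,t^{-j},
\end{equation}
where $\log u$ involves no negative powers of $t$.

By Vandermonde's determinant some $\pi_j$ is non-zero. Hence there is a largest integer $a$ with $\log\varphi\in F+\varpi^a\hat A$. Write $\log\varphi=c_0+\varpi^ah$ with $c_0\in F$ and $h\in\hat A$. By maximality the reduction $\bar h$ is a non-constant function on $\mathcal X_k$, say of degree $\delta\ge\gamma$. Its poles are among the points $y$.

By \eqref{expansion} we have $v(\pi_j)\ge a$ for all $j\ge0$. The $\pi_j$ satisfy the linear recurrence with characteristic polynomial $\prod(t-t_i)\equiv t^{s_y}\pmod\varpi$. Therefore
\[
v(\pi_j)\ge a+\lfloor j/s_y\rfloor .
\]
If $\bar h$ has a pole of order $j$ at $y$, then $v(\pi_j)=a+v(j)\le a+e\log_2\delta$. It follows that $j\le s_y(1+e\log_2\delta)$. Summing over $y$ gives $\delta\le se\log_2(2\delta)$. The lemma follows, as $\delta/\log_2(2\delta)$ is non-decreasing on the positive integers.
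\end{proof}

\subsection{Modular curves}

From now on $p\ge5$ is prime, and $H\subset\GL_2(\F_p)$ is either a Borel subgroup or a non-split Cartan subgroup. Accordingly we set
\[
(X,N,\mu)=(X_0(p),\,p,\,p+1)\quad\text{or}\quad(X_{\mathrm{ns}}(p),\,p^2,\,p^2-p),
\]
so that $\mu$ is the index of $H$. The curve $X$ has good reduction away from $p$ \cite{DR}.

Let $x\in X(\Qbar)$ be a non-cuspidal point with underlying elliptic curve $E$. For a finite subgroup $C\subset E$ of order prime to $p$, we write $x/C$ for the point given by $E/C$ with the induced level structure. As $H$ contains the scalars, $x/E[j]=x$ for $p\nmid j$. For such $j$, the Hecke operator is $T_jx=\sum_{\#C=j}x/C$. Together, $T_1x,\dots,T_Mx$ involve at most $\sum_{j\le M}\sigma_1(j)\le M^2$ points.

The Jacobian of $X$ is $\Q$-isogenous to $\prod A_f$, where $f$ runs over the Galois orbits of newforms of level $N$. In the non-split case this is Chen's theorem \cite{Chen}. The isogeny commutes with the $T_j$, by the Eichler--Shimura relation. For a divisor $D$ of degree zero on $X_{\Qbar}$, we write $D_f$ for its image in $A_f(\Qbar)\otimes\Q$. The $T_j$ act on $A_f$ through the coefficient field of $f$. So if $D_f\ne0$ for exactly $R$ newforms $f$, then the classes of any $R+1$ of the divisors $T_jD$ are linearly dependent.

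\begin{lemma}\label{mod2}
Let $F/\Q_2$ be a finite extension whose residue field $k$ has $q=2^r$ elements, with $r$ even.
\begin{enumerate}[\upshape(i)]
\item Every non-constant function on $X_k$ has degree at least $\mu/(12(q+1))$.
\item Let $\eta_q\in\Z[T]$ be the monic polynomial with
\[
\eta_q(z+2/z)=z^r+(2/z)^r-1-q.
\]
Then $\eta_q(T_2)D$ reduces to zero for every divisor $D$ on $X_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
The supersingular curve $y^2+y=x^3$ has $24$ automorphisms, and its Frobenius over $\F_4$ is the scalar $-2$. It therefore gives at least $\mu/12$ points of $X(\F_4)$, which proves (i).

By the Eichler--Shimura relation, $T_2$ acts on reductions of divisors as $\Phi+2\Phi^{-1}$, where $\Phi$ is the Frobenius permutation of $X(\overline\F_2)$. The reduction of $D$ is fixed by $\Phi^r$, which proves (ii).
\end{proof}

By a non-CM point we mean a non-cuspidal point whose elliptic curve has no CM. The next lemma is a variant of \cite[Section~2]{DS}.

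\begin{lemma}\label{inj}
Let $D\ne0$ be a divisor supported on non-CM points. Let $t=\sum_{j\le M}c_jT_j$, with $c_j\in\Z$ and $c_M\ne0$. Then $tD\ne0$.
\end{lemma}

\begin{proof}
We may assume that $D$ is supported on a single Hecke orbit $\{x/C\}$. Each point of this orbit is $x/C$ for a unique cyclic $C$, and every isogeny $E\to E/C$ is then an integer multiple of the quotient map. Choose $x/C$ in the support of $D$ with $C$ cyclic of maximal order, and choose a cyclic $C'\supset C$ with $[C':C]=M$.

Suppose that $x/C'$ appears in $T_j(x/C'')$, where $j\le M$, the group $C''$ is cyclic, and $x/C''$ is in the support of $D$. Then there is an isogeny $E\to E/C'$ of degree $j\cdot\#C''\le\#C'$ that kills $C''$. Its kernel must be $C'$, so $j=M$ and $C''=C$. Thus the coefficient of $x/C'$ in $tD$ is $c_M$ times that of $x/C$ in $D$.
\end{proof}

\begin{proposition}\label{span}
Given $n$ and $B$, there is a constant $c_1>0$ with the following property. Let $D\neq0$ be a divisor of degree zero on $X$, supported on at most four non-CM points, all defined over a number field $L$ of degree at most $n$. Then there are at least $c_1\sqrt{N/\log N}-1$ newforms $f$ of level $N$ with $\dim A_f>B$ and $D_f\neq0$.
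\end{proposition}

\begin{proof}
Let $R$ be the number of such newforms. Let $F$ be a completion of $L(\sqrt{-3})$ above $2$. Its ramification index and the size $q$ of its residue field are bounded in terms of $n$.

Only finitely many algebraic integers of degree at most $B$ have all their conjugates in $[-2\sqrt2,2\sqrt2]$. Let $g\in\Z[T]$ be a monic polynomial vanishing at all of them. Then $g(T_2)$ kills every $A_f$ of dimension at most $B$.

Put $D'=g(T_2)\eta_q(T_2)D$. At most $R$ newforms have $D'_f\ne0$. So there is a non-trivial integer combination $t$ of the $T_j$, with $j\le2R+2$ and $p\nmid j$, such that $Z=tD'$ is torsion. The divisor $Z$ is non-zero by Lemma \ref{inj}. It equals $\eta_q(T_2)\,t\,g(T_2)D$, so it reduces to zero by Lemma \ref{mod2}(ii). Its support has $O_{n,B}((R+1)^2)$ points. Lemmas \ref{log} and \ref{mod2}(i) now give $(R+1)^2\gg_{n,B}\mu/\log\mu$.
\end{proof}

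\section{Real quadratic fields}

In this case the Atkin--Lehner involution $w_p$ already supplies a suitable divisor.

\begin{proof}[Proof of Theorem \ref{Thm3}]
Let $x\in X_0(p)(K)$ be the point given by the isogeny, and put $D=x-w_p(x)$. Then $D\ne0$, since a non-CM curve has no endomorphism of degree $p$. Let $R$ be the number of newforms with $D_f\ne0$.

If $D_f\ne0$, then $w_p$ acts as $-1$ on $A_f$. Hence $w(f)=+1$, and also $w(f\otimes\chi_K)=\chi_K(-p)w(f)=+1$. Moreover $A_f(K)$ is infinite. Kolyvagin and Logachev \cite{KL} proved that $A_g(\Q)$ is finite for any newform $g$ with $L(g,1)\ne0$. Applying this to $f$ and $f\otimes\chi_K$ gives $L(f,1)L(f\otimes\chi_K,1)=0$.

It remains to bound $R$. As $R+1<p$, there is a non-trivial integer combination $t$ of $T_1,\dots,T_{R+1}$ for which $tD$ is torsion. Take $F$ to be an unramified extension, with residue field $\F_4$, of a completion of $K$ above $2$. Then $e\le2$, $\eta_4=T^2-9$ and $\gamma\ge(p+1)/60$. The divisor $Z=t(T_2^2-9)D$ is non-zero, is torsion, and reduces to zero. Since $(T_2^2-9)x$ involves $7$ points, the support of $Z$ has at most $14(R+1)^2$ points. Lemma \ref{log} gives
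\[
14(R+1)^2\ge\frac{\gamma}{2\log_2(2\gamma)}\ge\frac{p}{120\log_2p}.\qedhere
\]
\end{proof}

If instead $K$ is imaginary and $p$ splits, then $w(f\otimes\chi_K)=-1$ for these $f$, and the divisor $x-w_p(x)$ need not produce anything unexpected. We therefore need a different construction.

\section{Unforced representations}

Fix $d\ge1$ and put $b=6\cdot d!$. Choose a power $2^\nu>4b$ and two distinct primes $\ell_1,\ell_2>300d$ that are congruent to $1$ modulo $2^\nu$. Put
\[
m=\ell_1^2\ell_2^2,\qquad n=(dm^4)!.
\]
The aim of this section is to prove the following result.

\begin{proposition}\label{key}
Let $E$ be a non-CM elliptic curve over a number field $K$ of degree at most $d$, whose mod $\ell_i$ image contains $\SL_2(\F_{\ell_i})$ for $i=1,2$. Suppose that $p>n$ and that the mod $p$ image of $E$ lies in $H$. Then there are a Galois field $L$ of degree at most $n$ and a divisor $D\ne0$ of degree zero on $X$ such that:
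\begin{itemize}
\item $D$ is supported on four non-CM points of $X(L)$; and
\item every irreducible constituent of the complex representation spanned by the $\Gal(L/\Q)$-conjugates of $D$ is unforced at level $N$.
\end{itemize}
\end{proposition}

We call a complex representation of a finite group \emph{hyperbolic} if it has the form $\alpha\oplus\alpha^\vee$. Equivalently, it is self-dual and contains every self-dual irreducible representation with even multiplicity. This property is preserved by restriction, by induction, and by tensoring with a self-dual representation.

\subsection{A representation of $\PSL_2(\Z/\ell^2\Z)$}

Let $\ell$ be $\ell_1$ or $\ell_2$, and put $S=\SL_2(\Z/\ell^2\Z)/\{\pm1\}$. This group is perfect, has trivial centre, and has $\PSL_2(\F_\ell)$ as its only simple quotient. Let $S^1\cong\mathfrak{sl}_2(\F_\ell)$ be the kernel of $S\to\PSL_2(\F_\ell)$. Let $P$ be the Sylow $\ell$-subgroup of $S$ formed by the matrices that are upper triangular and unipotent modulo $\ell$. For a primitive $\ell$-th root of unity $\zeta$, define a character of $P$ and a representation of $S$ by
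\[
\psi_\zeta\begin{pmatrix}*&*\\ \ell z&*\end{pmatrix}=\zeta^{z},\qquad \theta_\zeta=\Ind_P^S\psi_\zeta .
\]
The dimension of $\theta_\zeta$ is $(\ell^2-1)/2$, which is even.

\begin{lemma}\label{theta}
The representation $\theta_\zeta$ is irreducible, faithful and self-dual. Every automorphism of $S$ that preserves its isomorphism class is inner.
\end{lemma}

\begin{proof}
On $S^1$, the character $\psi_\zeta$ is $Y\mapsto\zeta^{\operatorname{tr}(YY_0)}$, where $Y_0=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. The centraliser of $Y_0$ in $\PSL_2(\F_\ell)$ is $P/S^1$, so $\theta_\zeta$ is irreducible by Clifford theory. The matrices $Y_0$ and $aY_0$ are conjugate under $\SL_2(\F_\ell)$ only if $a$ is a square, and in that case a diagonal element conjugates $\psi_\zeta$ to $\psi_{\zeta^a}$. So $\theta_{\zeta^a}\cong\theta_\zeta$ if and only if $a$ is a square modulo $\ell$. As $\ell\equiv1\pmod 4$, the representation $\theta_\zeta$ is self-dual.

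The kernel of $\theta_\zeta$ does not contain the minimal normal subgroup $S^1$. It therefore meets $S^1$ trivially and centralises it. As $S^1$ is its own centraliser, the kernel is trivial.

We claim that every automorphism $\alpha$ of $S$ is conjugation by an element of $\GL_2(\Z/\ell^2\Z)$. The subgroup $S^1$ is characteristic, and after such a conjugation we may assume that $\alpha$ is trivial on $\PSL_2(\F_\ell)$. By Schur's lemma it acts on $S^1$ by a scalar. Let $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Since $\sum_{j<\ell}\mathrm{Ad}(u)^j=(\mathrm{Ad}(u)-1)^{\ell-1}=0$ on $S^1$, all elements of $uS^1$ have the same $\ell$-th power. So $\alpha$ fixes $u^\ell\ne1$, and the scalar is $1$. Thus $\alpha$ is given by a $1$-cocycle of $\PSL_2(\F_\ell)$ with values in $\mathfrak{sl}_2(\F_\ell)$. The claim follows because $H^1(\SL_2(\F_\ell),\mathfrak{sl}_2(\F_\ell))=0$ for $\ell\ge7$ \cite[Lemma~2.48]{DDT}.

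Finally, conjugation by $\mathrm{diag}(a,1)$ is inner if $a$ is a square, and does not preserve $\theta_\zeta$ otherwise.
\end{proof}

\begin{lemma}\label{hyp}
Let $\Delta\subset S$ be a subgroup with a normal subgroup $I$ of order at most $b$ such that $\Delta/I$ is cyclic. Then $\theta_\zeta|_\Delta$ is hyperbolic.
\end{lemma}

\begin{proof}
Lift a generator of $\Delta/I$ to $\Delta$, and write the lift as the product of its $\ell$-part $\phi_\ell$ and its prime-to-$\ell$ part $\phi'$. As $\#I<\ell$, the element $\phi_\ell$ centralises $I$. So $\Delta=\Delta'\times\langle\phi_\ell\rangle$, where $\Delta'=\langle I,\phi'\rangle$ has order prime to $\ell$.

Since $\theta_\zeta$ is induced from an $\ell$-group, its restriction to $\Delta'$ is a sum of $(\ell^2-1)/(2\#\Delta')$ copies of the regular representation. If this number were odd, then $\Delta'$ would contain a Sylow $2$-subgroup of $S$. Such a subgroup is dihedral of order at least $2^\nu$, so its commutator subgroup has order at least $2^{\nu-2}>b$. This is impossible, as that commutator subgroup lies in $I$. Hence $\theta_\zeta|_{\Delta'}$ is hyperbolic.

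Decomposing into eigenspaces for $\phi_\ell$, which is central in $\Delta$ and of odd order, gives $\theta_\zeta|_\Delta=\theta_0\oplus\alpha\oplus\alpha^\vee$. Here $\theta_0$ is the space fixed by $\phi_\ell$. Comparing multiplicities on $\Delta'$ shows that $\theta_0|_{\Delta'}$ is hyperbolic. As $\Delta$ acts on $\theta_0$ through $\Delta'$, the lemma follows.
\end{proof}

\subsection{The divisor}

Let $E/K$ be as in Proposition \ref{key}, and let $x\in X(K)$ be the corresponding point. Let $\tilde K$ and $L$ be the Galois closures over $\Q$ of $K$ and of $K(E[m])$. Then $[L:\Q]\le n$. Put
\[
G=\Gal(L/\Q),\qquad G_0=\Gal\big(L/\tilde K(\zeta_m)\big),
\]
where $\zeta_m$ is a primitive $m$-th root of unity. The subgroup $G_0$ is normal in $G$. We write $S_i$ and $P_i$ for the groups $S$ and $P$ attached to $\ell_i$.

The action on $E[m]$ gives a homomorphism $\rho:G_0\to S_1\times S_2$, and this is surjective. Indeed, the image of $G_0$ in $\SL_2(\F_{\ell_i})$ has index at most $d!$. The group $\SL_2(\F_{\ell_i})$ is generated by elements of order $\ell_i$, so it has no proper subgroup of index less than $\ell_i$. A subgroup of $\SL_2(\Z/\ell_i^2\Z)$ that surjects onto $\SL_2(\F_{\ell_i})$ is the whole group \cite[IV, \S3.4, Lemma~3]{SerreAb}. Goursat's lemma completes the argument.

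The cyclic subgroups of order $m$ in $E$ form the set $\mathbb P^1(\Z/\ell_1^2\Z)\times\mathbb P^1(\Z/\ell_2^2\Z)$. On this set the map $C\mapsto x/C$ is $G_0$-equivariant, and it is injective as $E$ has no CM. Let $D$ be the image of
\[
\big([1:0]-[1:\ell_1]\big)\otimes\big([1:0]-[1:\ell_2]\big).
\]
This is a non-zero divisor of degree zero, supported on four non-CM points of $X(L)$.

The group $P_i$ permutes the $\ell_i$ points $[1:\ell_it]$, and an element with lower left entry $\ell_iz$ acts by $t\mapsto t+z$. So $[1:0]-[1:\ell_i]$ is a sum of eigenvectors for $P_i$ with characters $\psi_\zeta$, $\zeta\neq1$. By Frobenius reciprocity, the $G_0$-span of $D$ is a sum of representations $\theta\circ\rho$. Here $\theta=\theta_1\otimes\theta_2$, and $\theta_i$ is one of the representations $\theta_\zeta$ of $S_i$.

Now let $\tau$ be a \emph{self-dual} irreducible constituent of the $G$-span of $D$. We must show that $w(f\otimes\tau)=+1$ for all $f$ of level $N$. The restriction $\tau|_{G_0}$ contains some $\theta\circ\rho$ as above. Let $G_1\subset G$ be the stabiliser of its isomorphism class.

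\begin{lemma}\label{clifford}
The map $\rho$ extends to a homomorphism $(\rho_1,\rho_2):G_1\to S_1\times S_2$. There is a self-dual representation $\sigma$ of $G_1/G_0$ such that
\[
\tau=\Ind_{G_1}^G\beta,\qquad \beta=(\theta_1\circ\rho_1)\otimes(\theta_2\circ\rho_2)\otimes\sigma .
\]
Moreover, $\dim\tau$ is even and $\det\tau=1$.
\end{lemma}

\begin{proof}
The representation $\theta$ is faithful, because the $\theta_i$ are faithful and the $S_i$ have trivial centre. So $G_1$ normalises $\ker\rho$, and acts on $S_1\times S_2$ by automorphisms preserving $\theta$. The $S_i$ are centreless, indecomposable and not isomorphic, so each is characteristic by the Krull--Schmidt theorem. By Lemma \ref{theta} the automorphisms are inner. As $S_1\times S_2$ has trivial centre, this defines the extension of $\rho$.

By the theorems of Clifford and Gallagher \cite[Theorem~6.11 and Corollary~6.17]{Isaacs}, the representation $\tau$ has the stated form for a unique irreducible $\sigma$. Since $\tau$ and the $\theta_i$ are self-dual, uniqueness shows that $\sigma$ is self-dual.

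Finally, $\dim\theta$ is even, $\det\theta=1$ as the $S_i$ are perfect, and $(\det\sigma)^2=1$. So $\beta$ has even dimension and trivial determinant, and therefore so does $\tau$.
\end{proof}

Let $\mathfrak p$ be any prime of $L$ above $p$, and let $I\subset\Delta$ be its inertia and decomposition groups in $G_1$. Since $p>n$, the group $I$ is cyclic. Since $p$ is unramified in $\Q(\zeta_m)$, we have
\begin{equation}\label{index}
[I:I\cap G_0]\le d!.
\end{equation}
We study $\beta|_\Delta$ according to the reduction of $E$ at $\mathfrak p$.

\subsection{Potentially good reduction}

\begin{lemma}\label{good}
If $\#\rho_i(I)\le b$ for some $i$, then $\beta|_\Delta$ is hyperbolic. This is the case if $E$ has potentially good reduction at $\mathfrak p$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{hyp} to $\rho_i(\Delta)$. This shows that one of the three tensor factors of $\beta|_\Delta$ is hyperbolic, and the other two are self-dual. If the reduction is potentially good, then $I\cap G_0$ acts on $E[m]$ through a group of order at most $6$, as $p\ge5$. So $\#\rho_i(I)\le b$ by \eqref{index}.
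\end{proof}

\subsection{Potentially multiplicative reduction}

This case is the reason for using two auxiliary primes.

\begin{lemma}\label{mult}
If $E$ has potentially multiplicative reduction at $\mathfrak p$, then $\beta^I$ is a hyperbolic representation of $\Delta/I$.
\end{lemma}

\begin{proof}
By the theory of the Tate curve, $I\cap G_0$ acts on $E[m]$ by matrices $\pm\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ in a suitable basis. If $\rho_i(I\cap G_0)$ is trivial for some $i$, then we are done by \eqref{index} and Lemma \ref{good}.

Otherwise, each of the cyclic groups $\rho_i(I)$ contains $\left(\begin{smallmatrix}1&\ell_i\\0&1\end{smallmatrix}\right)$ in that basis. The centraliser of this element in $S_i$ is a Sylow $\ell_i$-subgroup, so $\rho_i(I)$ is an $\ell_i$-group. Also $\#\sigma(I)\le d!<\ell_i$ by \eqref{index}. The groups $\rho_1(I)$, $\rho_2(I)$ and $\sigma(I)$ thus have pairwise coprime orders, and so
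\[
\beta^I=\theta_1^I\otimes\theta_2^I\otimes\sigma^I .
\]
Each factor is a self-dual representation of the cyclic group $\Delta/I$.

As $\rho_i(I)$ has odd order and $\theta_i$ is self-dual, $\dim\theta_i^I\equiv\dim\theta_i\equiv0\pmod2$. Hence $\theta_i^I$ is either hyperbolic, or the sum of a hyperbolic representation and $1\oplus\varepsilon$, where $\varepsilon$ is the character of order $2$. Since $(1\oplus\varepsilon)\otimes(1\oplus\varepsilon)$ is hyperbolic, so is $\theta_1^I\otimes\theta_2^I$, and so is $\beta^I$.
\end{proof}

\subsection{Root numbers}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\tau$ be as above, and let $f$ be a newform of level $N$. For each place $v$ of $\Q$, let $V_v$ be the Weil--Deligne representation of $f$ at $v$, normalised to have trivial determinant. By definition, $w(f\otimes\tau)=\prod_vw(V_v\otimes\tau)$. We use the standard identity \cite[\S\S3--4]{Tate}
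\begin{equation}\label{dual}
w(\alpha\oplus\alpha^\vee)=(\det\alpha)(-1),
\end{equation}
together with the fact that $\tau$ has even dimension and trivial determinant.

At infinity, $V_\infty$ has root number $-1$ and is unchanged by twisting with the sign character. So $w(V_\infty\otimes\tau)=(-1)^{\dim\tau}=1$.

At a prime $v\ne p$ we have $V_v=\xi\oplus\xi^{-1}$ with $\xi$ unramified. So $w(V_v\otimes\tau)=1$ by \eqref{dual}.

It remains to consider $v=p$. By Mackey's formula, the restriction $\tau_p$ of $\tau$ to a decomposition group at $p$ is a sum of representations induced from conjugates of the various $\beta|_\Delta$.

Suppose that $N=p$. By Lemmas \ref{good} and \ref{mult}, every $\beta^I$ is hyperbolic. Hence so is the space $\tau^{I_p}$ of inertia invariants of $\tau_p$. Here $V_p$ is the special representation twisted by an unramified character $\chi$ with $\chi^2=1$. Therefore (see \cite[\S4]{Tate}, or \cite[Theorem~2]{Roh96})
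\[
w(V_p\otimes\tau)=\det(\chi\otimes\tau_p)(-1)\cdot\det\big(-\mathrm{Frob}_p\mid\chi\otimes\tau^{I_p}\big)=1 .
\]

Suppose that $N=p^2$. Then $E$ has potentially good reduction at every prime above $p$. For otherwise an inertia group of $K$ would act on $E[p]$ with eigenvalues in $\F_p$ whose ratio is the cyclotomic character. In a non-split Cartan subgroup only the scalars have eigenvalues in $\F_p$, so this would force $p-1\le d$. By Lemma \ref{good}, we can therefore write $\tau_p=\alpha\oplus\alpha^\vee$. Then \eqref{dual} gives
\[
w(V_p\otimes\tau)=\det(V_p\otimes\alpha)(-1)=(\det\alpha)(-1)^2=1 .\qedhere
\]
\end{proof}

\begin{remark}
The argument needs $\rho$ to be surjective, which fails for CM curves. This is as it should be. The Hecke orbit of a CM point consists of Heegner points, and the rank these produce is accounted for by root numbers equal to $-1$.
\end{remark}

\section{Uniform bounds}

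We will use three known results.
\begin{itemize}
\item The modular curve of a congruence subgroup of index $i$ in $\PSL_2(\Z)$ has gonality at least $7i/800$ over $\C$ (Abramovich \cite{Abramovich}).
\item A curve over a number field with complex gonality greater than $2d$ has finitely many points of degree at most $d$ over that field (Frey \cite{Frey}, using Faltings' theorem).
\item The adelic Galois image of a non-CM elliptic curve over a number field is open (Serre \cite{Serre}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Take $\ell_1$, $\ell_2$ and $n$ as in Section 4. Suppose first that the mod $\ell$ image of $E$ does not contain $\SL_2(\F_\ell)$, where $\ell=\ell_1$ or $\ell_2$. Then $E$ gives a point of degree at most $d$ over $\Q(\zeta_\ell)$ on the quotient of $X(\ell)$ by a proper subgroup of $\PSL_2(\F_\ell)$. This subgroup has index at least $\ell>300d$, so the quotient has gonality greater than $2d$. Hence $j(E)$ lies in a finite set depending only on $d$.

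For each non-CM $j$ in this set, fix a curve $E_j$ over $\Q(j)$ with that $j$-invariant. For large $p$ its mod $p$ image contains $\SL_2(\F_p)$. If $p>2d$, this remains true over any extension of degree at most $2d$, and $E$ becomes isomorphic to $E_j$ over such an extension. So this case does not arise once $p_0$ is large enough.

We may therefore apply Proposition \ref{key}, and obtain $L$ and $D$. By Proposition \ref{span}, there are at least $c_1\sqrt{N/\log N}-1$ newforms $f$ with $\dim A_f>B$ and $D_f\ne0$. For each of these, the Galois span of $D$ has a non-zero equivariant map to $A_f(L)\otimes\C$. So one of its irreducible constituents occurs in $A_f$. There are at most $n$ such constituents up to isomorphism. Each has order at most $n$ and is unforced at level $N$. One of them therefore satisfies
\[
u_B(N,\tau)\ge\frac1n\Big(c_1\sqrt{N/\log N}-1\Big),
\]
and the theorem follows with $c=c_1/(2n)$, after enlarging $p_0$.
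\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
(i) Take $n=n(d)$, and let $B$ be given by Conjecture S(i). For large $p$ the conclusion of Theorem \ref{Thm1} is then impossible. So only finitely many primes $p$ can divide the degree of a cyclic isogeny.

Fix one of them. For large $a$, the curve $X_0(p^a)$ has finitely many points of degree at most $d$. Above each non-CM $j$-invariant that arises, the least degree of a point of $X_0(p^{a'})$ tends to infinity with $a'$, because the $p$-adic image is open. This bounds the exponent of $p$, and hence the degree of the isogeny. A rational point of $X_0^+(M)$ lifts to a point of degree at most $2$ on $X_0(M)$, which gives the last assertion.

(ii) Suppose that the mod $p$ image does not contain $\SL_2(\F_p)$. By Dickson's classification \cite[\S2]{Serre}, it lies in a Borel subgroup, or lies in the normaliser of a Cartan subgroup, or has projective image of order at most $60$. Over an extension of $K$ of degree at most $60$, it therefore lies in a Borel subgroup or a non-split Cartan subgroup. For large $p$, Theorem \ref{Thm1} with $60d$ in place of $d$ contradicts Conjecture S(i) or S(ii). When $K=\Q$ the determinant is surjective, so the image is all of $\GL_2(\F_p)$.
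\end{proof}

\end{document}
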